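# Explicit restricted isometries with $k=m^{3/4-o(1)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time construction of real $m\times N$ matrices with $m/N\to0$ and restricted isometry constant $\delta_k\to0$ for $k=m^{3/4-o(1)}$. The best previous exponent was $2/3$. It is due to Kümmerle and Mixon, who also proved that no argument using only the absolute values of the Gram matrix can exceed it.

## 1. Introduction

The restricted isometry constant $\delta_k(\Phi)$ is the least $\delta$ such that
$$(1-\delta)\|x\|^2\le\|\Phi x\|^2\le(1+\delta)\|x\|^2$$
for all $x$ with at most $k$ nonzero entries. Random matrices with $m$ rows have small $\delta_k$ for $k$ nearly linear in $m$. Tao [17] asked for explicit matrices that do as well, and suggested fast certification as an alternative. Natarajan and Wu [15] and Weed [19] showed that even approximate certification is hard in the worst case. We return to the construction problem.

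In the formulation of [12], one seeks a polynomial-time computable family of $m\times N$ matrices with
$$m\to\infty,\qquad m/N\to0,\qquad \delta_k\to0,\qquad k=m^{\alpha-o(1)},$$
and $\alpha$ as large as possible.

| $\alpha$ | Source |
|---|---|
| $1/2$ | coherence bounds, e.g. DeVore [6] |
| $1/2+5.5\cdot10^{-28}$ | Bourgain, Dilworth, Ford, Konyagin, Kutzarova [3] |
| $1/2+8.15\cdot10^{-8}$ | Ford, Kutzarova, Shakan [10] |
| $2/3$ | Kümmerle, Mixon [12] (November 2026) |
| $3/4$ | this paper |

Kümmerle and Mixon also prove that bounding $\delta_k$ through the entrywise absolute value of $\Phi^*\Phi-I$ requires $k=o(m^{2/3})$. So a larger exponent must use cancellation between phases.

**Theorem 1.** Fix $\varepsilon,\delta\in(0,1/2)$ and an integer $R\ge1$. For every sufficiently large $m$, a deterministic algorithm running in time $m^{O(1)}$ constructs a real $m\times Rm$ matrix with unit-norm columns and $\delta_k\le\delta$, where $k=\lfloor m^{3/4-\varepsilon}\rfloor$. The exponent of the running time is an absolute constant.

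As in [12], entries are output to any requested precision.

**Corollary 2.** There is an explicit family of real $m\times N$ matrices with unit-norm columns, $m/N\to0$, $\delta_k\to0$ and $k=m^{3/4-o(1)}$.

The optimal exponent $\alpha=1$ remains open. Our constants are very large, and $N/m$ in Corollary 2 grows very slowly. In particular, we do not match the polynomial aspect ratio of [3].

### Outline

We work on a group $G$ of size about $h^4$, with sparsity about $h^3$. The construction has three parts.

1. We build a constant number $J$ of unitaries $W_j$ such that $[W_1^*,\dots,W_J^*]$ amplifies the squared norm of a sparse vector by at most $\sigma J$. The constant $\sigma$ is as small as we like.
2. We build a constant number of permutations of $G$. Given a sparse vector, each point of its support is discarded for a $1/J$ fraction of the permutations. On what remains, the cross terms between different $W_j$ tend to zero.
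3. An isometry of constant size distributes the input among the permutations and the unitaries. For every input, the discarded part has squared norm $O(R/J)$. By part 1 its image has squared norm $O(\sigma R)$.

The main new ingredients are this composition and the dichotomy behind part 2 (Lemma 9). A part of a vector with low additive energy is controlled by a fourth-moment bound. A part with high energy has a majorant with small Fourier $\ell_1$ norm, and that majorant controls it after every *other* quadratic shear.

Part 1 adapts Indyk's alternation of extractors and unbiased bases [11]; see also [9]. Lemma 9 draws on the Stein–Tomas argument [18] and on low-energy decompositions [1]. We also need linear condensers with a constant number of seeds. Such condensers were built over $\mathbb F_2$ by Li and Zhong [14] and Li [13], from dimension expanders, the polynomial Freiman–Ruzsa theorem and curve mergers. Section 3 follows their plan, which goes back to [2], and proves the version we need directly.

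## 2. Preliminaries

Write $\mathbb F=\mathbb F_3$ and $\omega=e^{2\pi i/3}$. Entropies and unmarked logarithms are in base 3. Norms and convolutions use counting measure, and $\|\cdot\|$ is the Euclidean or operator norm. $P_T$ is the projection onto the coordinates in $T$.

The parameter $n$ is large, and "constant" means independent of $n$. "Construct" means compute in time $C\cdot3^{C_0n}$, with $C$ constant and $C_0$ absolute.

A set has **$H$-load** at most $L$ if it has at most $L$ points in every coset of the subspace $H$. A **$\beta$-cover** of $S$ is a finite list of subsets $S_s\subseteq S$ such that each point of $S$ is missing from at most a $\beta$ fraction of them.

We use two published results.

**Fact A (Bourgain–Yehudayoff [4]).** There are absolute constants $d_0$ and $c_0>0$ such that, for all large $n$, there are strictly increasing partial maps $f_1,\dots,f_{d_0}$ from $[n]$ to $[n]$ with $|\bigcup_i f_i(B)|\ge(1+c_0)|B|$ whenever $|B|\le n/2$.

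Such a map is determined by its domain and image. So exhaustive search finds these maps in time $2^{O(n)}$.

**Fact B ([5, Theorem II.13]).** For an $a\times b$ standard Gaussian matrix, the largest singular value exceeds $\sqrt a+\sqrt b+t$ with probability at most $e^{-t^2/2}$. If $a\ge b$, the smallest is below $\sqrt a-\sqrt b-t$ with probability at most $e^{-t^2/2}$.

**Chirps.** Let $G$ be a finite $\mathbb F$-vector space and $Q$ a quadratic form on its dual. Let $W_Q$ be the unitary on $\mathbb C^G$ that multiplies the Fourier coefficient at $\xi$ by $\omega^{Q(\xi)}$. Then $W_QW_{Q'}=W_{Q+Q'}$.

Let $H=H(Q)\subseteq G$ be the annihilator of the radical of $Q$. Completing the square shows that
$$W_Q\ \text{ is convolution with }\ c\,|H|^{-1/2}\,\omega^{Q^*(x)}\,1_H(x),\tag{1}$$
where $|c|=1$ and $Q^*$ is a nondegenerate form on $H$. If $Q$ is a direct sum, then $H$ and $Q^*$ are the corresponding direct sums. On the field $\mathbb F_{3^d}$, the form $\operatorname{Tr}(\lambda\xi^2)$ is nondegenerate for every $\lambda\ne0$.

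## 3. Linear condensers with a constant number of seeds

**Lemma 3 (peeling).** Let a finite set $S$ carry a finite list of partitions, indexed by $s$. Suppose that in every nonempty $Z\subseteq S$, at least half of the points $x$ have this property: for all but at most a $\beta$ fraction of $s$, the cell of $x$ in partition $s$ contains at most $L$ points of $Z$. Then $S$ has a $\beta$-cover in which $S_s$ has at most $L(1+\log_2|S|)$ points in each cell of partition $s$.

*Proof.* Start with $Z=S$. Remove the points with the stated property, and repeat. When $x$ is removed, put it in $S_s$ for each $s$ whose cell at $x$ has at most $L$ points of the current $Z$. There are at most $1+\log_2|S|$ rounds, and each adds at most $L$ points to a cell. ∎

The next lemma is the method of multiplicities [16, 7], in the form used for curve mergers [8].

**Lemma 4 (curves).** Let $Y\subseteq\mathbb F_q^\ell$, $D\ge1$ and $\beta>0$. Let $Y^+$ be the union of the images of all polynomial maps $c:\mathbb F_q\to\mathbb F_q^\ell$ of degree at most $D$ with $c(a)\in Y$ for at least $\beta q$ values of $a$. Then
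$$|Y^+|\le2^{(D/\beta+1)\ell}|Y|.$$

*Proof.* Polynomials with individual degrees below $q$ correspond bijectively to functions on $\mathbb F_q^\ell$. Put $\mu=\lceil D\ell/\beta\rceil$. Those vanishing to order $\mu$ on $Y$ form a subspace of codimension at most $\binom{\mu+\ell-1}{\ell}|Y|\le2^{(D/\beta+1)\ell}|Y|$.

For such a polynomial $P$ and a curve $c$ as above, $P\circ c$ has degree less than $D\ell q$. It has at least $\mu\beta q\ge D\ell q$ zeros, counted with multiplicity, so it is zero. Hence $P$ vanishes on $Y^+$. The functions vanishing on $Y^+$ have codimension $|Y^+|$, and the bound follows. ∎

Let $\mathcal M$ consist of the identity, the maps of Fact A, and their inverses. For $B\subseteq[n]$ put $N(B)=\{j:f(j)\in B\text{ for some }f\in\mathcal M\}$. With $c_1=\min(1,c_0)/d_0$,
$$|N(B)|\ge|B|+c_1\min(|B|,n-|B|).\tag{2}$$
For $|B|\le n/2$ this is Fact A. Otherwise, the images of the complement of $B$ contain at least $c_0(n-|B|)$ points of $B$. A $1/d_0$ share of these come from a single injective map, which gives (2).

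For $f\in\mathcal M$, define $T_f:\mathbb F^n\to\mathbb F^n$ by $(T_fx)_j=x_{f(j)}$ if $f(j)$ is defined, and $(T_fx)_j=0$ otherwise.

**Lemma 5.** For each $\eta\in(0,1/2)$ there is $c>0$ such that the following holds for large $n$. If $\gamma\in[\eta,1-\eta]$ and $Y\subseteq\mathbb F^n$ has $|Y|\le3^{\gamma n}$, then
$$S=\{(x,x'):\ x\in Y,\ x'\in Y,\ x+T_fx'\in Y\text{ for all }f\in\mathcal M\}$$
has size at most $3^{(2\gamma-c)n}$.

*Proof.* Put $\theta=c_1\eta/16$. We choose $c\le\theta$ at the end. Suppose $|S|>3^{(2\gamma-c)n}$, and let $(X,X')$ be uniform on $S$. Writing $\mathrm H$ for entropy, we have
$$\mathrm H(X)\ge(\gamma-c)n,\qquad I(X;X')\le cn.$$
Let $\alpha_j$ be the conditional law of $X_j$ given $X_{<j}$, and let $a_j=\mathrm H(\alpha_j)$. These are random, and $\sum_j\mathbb Ea_j=\mathrm H(X)$. Define $\alpha'_j,a'_j$ in the same way from $X'$.

*Step 1: many coordinates can gain entropy.* Let $p,p'$ be the laws of $X,X'$. The difference $-\log p(X)-\sum_ja_j$ is a sum of $n$ martingale differences of bounded variance. So it is $o(n)$ in probability, and the same holds for $X'$.

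Since $X\in Y$, we have $-\log p(X)\le(\gamma+\theta/2)n$ with probability $1-o(1)$. Also $p'(X')\le|Y|/|S|$ always. Hence, with probability $1-o(1)$,
$$\sum_ja_j\le(\gamma+\theta)n,\qquad\sum_ja'_j\ge(\gamma-2\theta)n.$$

Let $A=\{j:a_j>1-\theta\}$ and $B=\{j:a'_j\ge\theta\}$. On this event, $|A|\le(\gamma+2\theta)n$ and $|B|\ge(\gamma-3\theta)n$. The right side of (2) is nondecreasing in $|B|$, so
$$|N(B)\setminus A|\ge(c_1\eta-8\theta)n=c_1\eta n/2.$$
Therefore some fixed $f\in\mathcal M$ satisfies
$$\mathbb E\,\#\{j\notin A:f(j)\in B\}\ge c_2n,\qquad c_2=\frac{c_1\eta}{4|\mathcal M|}.\tag{3}$$

For laws $\alpha,\alpha'$ on $\mathbb F$, we have $\mathrm H(\alpha*\alpha')\ge\mathrm H(\alpha)$. By strict concavity, equality forces $\alpha'$ to be a point mass or $\alpha$ to be uniform. By compactness, the gain is at least some $\kappa=\kappa(\theta)>0$ whenever $\mathrm H(\alpha)\le1-\theta$ and $\mathrm H(\alpha')\ge\theta$.

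*Step 2: the gains add up.* Put $Z=X+T_fX'$. Reveal the coordinates of $X$ in order, and those of $X'$ in order, interleaved so that $X_j$ and $X'_{f(j)}$ are revealed together. This is possible because $f$ is increasing.

At step $t$, let $p_t$ be the conditional law of the newly revealed coordinates given the past. Let $q_t$ be their conditional law given the same past under the product measure $p\otimes p'$. At a joint step, $q_t=\alpha_j\otimes\alpha'_{f(j)}$. The chain rule gives
$$\sum_t\mathbb E\,D_{\rm KL}(p_t\|q_t)=I(X;X')\le cn.$$

Put $\zeta=\kappa c_2/3$. Consider the step that reveals $X_j$. By Pinsker's inequality and uniform continuity, the entropies of $Z_j$ under $p_t$ and under $q_t$ differ by at most $\zeta+K D_{\rm KL}(p_t\|q_t)$, for a constant $K=K(\zeta)$. The past at this step determines $Z_{<j}$. Summing over $j$ and using (3),
$$\mathrm H(Z)\ge\mathrm H(X)+\kappa c_2n-\zeta n-Kcn.$$
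If $(K+1)c\le\kappa c_2/3$, this exceeds $\gamma n$. That contradicts $Z\in Y$. ∎

**Proposition 6 (condenser).** For all $\eta,\beta\in(0,1)$ there is a constant $D$ such that, for large $n$ and every $0\le d\le n$, one can construct $d$-dimensional subspaces $K_1,\dots,K_D\subseteq\mathbb F^n$ with the following property. Every $S\subseteq\mathbb F^n$ with $|S|\le3^{n-d}$ has a $\beta$-cover in which $S_r$ has $K_r$-load at most $3^{\eta n}$.

*Proof.* Put $\nu=\eta/10$, and take $c$ from Lemma 5 with parameter $\nu$. Choose an integer $b$ with $bc\ge2$ and $2^{-b}\le\nu$. Put $D_0=(|\mathcal M|+2)^b$ and $\beta_0=\beta/2^{b+2}$. Choose $q=3^t\ge D_0$ so large that $2^{(D_0/\beta_0+1)/t}\le3^\nu$. Let $\ell$ be the least multiple of $t$ with $2^b\ell\ge n$, and regard $\mathbb F^n$ as a subspace of $\mathbb F^{2^b\ell}$.

*A short output.* Compose the halving maps $(x,x')\mapsto x,\ x',\ x+T_fx'$ in all ways, $b$ times. This gives linear maps $\phi_1,\dots,\phi_{D_0}:\mathbb F^n\to\mathbb F^\ell$. Each application of Lemma 5 lowers the rate $\gamma$ by $c/2$, until it reaches $\nu$. Hence
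$$|Y|\le3^{(1-\nu)\ell}\ \Longrightarrow\ \Big|\bigcap_i\phi_i^{-1}(Y)\Big|\le3^{\nu n+O(1)}.$$

Identify $\mathbb F^\ell$ with $\mathbb F_q^{\ell/t}$. Let $a\mapsto\psi_a(x)$ be the curve of degree less than $D_0$ that takes the values $\phi_i(x)$ at $D_0$ fixed points of $\mathbb F_q$. Each $\psi_a$ is $\mathbb F$-linear.

Suppose $|Y|\le3^{(1-2\nu)\ell}$. If $\psi_a(x)\in Y$ for at least $\beta_0q$ values of $a$, then every $\phi_i(x)$ lies in $Y^+$. Lemma 4 gives $|Y^+|\le3^{(1-\nu)\ell}$. So there are at most $3^{\nu n+O(1)}$ such $x$.

Now let $|Z|\ge3^{2\nu n}$. Let $Y$ be the set of values whose fibre in $Z$, under some $\psi_a$, has more than $3^{-(1-3\nu)\ell}|Z|$ points. Then $|Y|\le q3^{(1-3\nu)\ell}\le3^{(1-2\nu)\ell}$. Consequently, for uniform $x\in Z$ and $a\in\mathbb F_q$, with probability at least $1-2\beta_0$,
$$\#\{x'\in Z:\psi_a(x')=\psi_a(x)\}\le3^{-(1-3\nu)\ell}|Z|.\tag{4}$$

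*A long output.* Put $u=\lfloor(n-d)/\ell\rfloor\le2^b$. For each $r=(a_1,\dots,a_{2^b})\in\mathbb F_q^{2^b}$, let $K_r$ be a $d$-dimensional subspace of $\bigcap_{i\le u}\ker\psi_{a_i}$. Thus $D=q^{2^b}$.

Let $Z\subseteq S$ be nonempty, and take $x\in Z$ and $r$ uniformly. Apply (4) to the successive fibres of $x$. Given the earlier seeds and outputs, $x$ is uniform in its current fibre. So with probability at least $1-\beta/2$, the final fibre has size at most
$$\max\big(3^{2\nu n},\ 3^{n-d-(1-3\nu)u\ell}\big)\le3^{5\nu n}.$$
By Markov's inequality, Lemma 3 applies with $L=3^{5\nu n}$. The resulting loads are at most $(1+2n)3^{5\nu n}\le3^{\eta n}$. ∎

## 4. Chirps that spread every vector

**Proposition 7.** For all $\eta,\sigma\in(0,1)$ there is a constant $J$ such that, for large $n$, one can construct forms $Q_1,\dots,Q_J$ on the dual of $\mathbb F^n$ satisfying
$$\frac1J\sum_j\|P_{T_j}W_{Q_j}z\|^2\le\sigma\|z\|^2\tag{5}$$
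for all $z$ and all sets $T_j$ with $|T_j|\le3^{(1-\eta)n}$.

*Proof.* Call $\gamma\in(0,1]$ *attainable* if, for every $\sigma$, such a family exists for sets of size strictly less than $3^{(1-\gamma)n}$. The value $\gamma=1$ is attainable, since the sets are then empty. It suffices to show that $3\gamma/4$ is attainable whenever $\gamma$ is.

Take a family $(Q_j)$ for $\gamma$ with error $\sigma/3$. Put $\beta=\sigma/6$, $A=\lceil6/\sigma\rceil$ and $d=\lfloor\gamma n\rfloor$. Take $d$-dimensional subspaces $K_r$ from Proposition 6 with parameters $\gamma/8$ and $\beta$.

Identify the dual of $K_r$ with $\mathbb F_{3^d}$. For distinct $\lambda_1,\dots,\lambda_A$ in this field, put $Q_{r,a}(\xi)=\operatorname{Tr}(\lambda_a(\xi|_{K_r})^2)$. The new family consists of all sums $Q_j+Q_{r,a}$.

Let $|T_{j,r,a}|<3^{(1-3\gamma/4)n}$ and $\|z\|=1$. Call a coset of $K_r$ *heavy for $j$* if it contains more than $3^{d/2}/A$ points of $T_{j,r,a}$ for some $a$. For each $j$ and $r$, the number of heavy cosets is at most
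$$E=2A^2\,3^{(1-\gamma)n-\gamma n/4}.$$

Let $Z_j$ be the set of points that lie in a heavy coset for at least a $2\beta$ fraction of $r$. Choose $S\subseteq Z_j$ of size $\min(|Z_j|,3^{n-d})$, and take its cover from Proposition 6. Each point of $S$ lies both in $S_r$ and in a heavy coset for at least a $\beta$ fraction of $r$. Hence $\beta|S|\le E\,3^{\gamma n/8}$. For large $n$ this gives $|S|<3^{(1-\gamma)n}\le3^{n-d}$. So $S=Z_j$, and $|Z_j|<3^{(1-\gamma)n}$.

By the choice of $(Q_j)$, the squared norm of $W_{Q_j}z$ on heavy cosets, averaged over $j$ and $r$, is at most $\sigma/3+2\beta$.

Each $W_{Q_{r,a}}$ acts separately on the cosets of $K_r$. On a coset that is not heavy, write $M_a=P_{T_{j,r,a}}W_{Q_{r,a}}$. By (1), for $a\ne a'$,
$$\|M_aM_{a'}^*\|\le(3^{d/2}/A)\,3^{-d/2}=1/A.$$
So the block matrix $(M_aM_{a'}^*)$ has norm at most 2, and $\sum_aM_a^*M_a\preceq2I$. These cosets therefore contribute at most $2/A$ to the average. The total is at most $\sigma/3+2\beta+2/A\le\sigma$. ∎

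From now on fix $\eta\in(0,1/4)$, and put $h=3^n$ and $e=\lceil\eta n\rceil$. Let
$$G=B\times G_0\times G_1\times G_2\times G_3,$$
where the factors have dimensions $n,\ n-2e,\ n,\ n,\ e$ over $\mathbb F$. Identify $G_1$ and $G_2$ with $\mathbb F_h$. Put
$$k_*=3^{(1-\eta)(3n-2e)}.$$

**Proposition 8.** For every $\sigma\in(0,1)$ there is a constant $J$ such that, for large $n$, one can construct unitaries $W_1,\dots,W_J$ on $\mathbb C^G$ with the following properties.

**(a)** If $|T|\le k_*$, then $\sum_j\|P_TW_jz\|^2\le\sigma J\|z\|^2$ for all $z$.

**(b)** If $j\ne j'$, then $W_{j'}W_j^*=XW_Q$. Here $X$ is a linear combination of $O(1)$ translations with coefficients of modulus at most 1. The form $Q$ is a direct sum over the factors of $G$, and $H(Q)$ has one of two types, with $H_i\subseteq G_i$:

- *short:* $H_1\times H_2\times G_3$, with $|H_1|\le|H_2|$;
- *long:* $H_0\times G_1\times G_2\times G_3$.

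*Proof.* For $i=0,1,2$, take forms $Q^{i}_{j_i}$ for $G_i$ from Proposition 7, with error $\sigma/3$. For $j=(j_0,j_1,j_2)$, let $W_j$ be the chirp of
$$Q^0_{j_0}\ \oplus\ (Q^1_{j_1}+O_{j_0})\ \oplus\ (Q^2_{j_2}+O_{j_0j_1})\ \oplus\ O_j .$$
It acts trivially on $B$. Each offset $O$ is a form $\operatorname{Tr}(\lambda\xi^2)$, to be chosen below. Let $J$ be the number of triples $j$.

(a) Put $k_i=|G_i|^{1-\eta}$, so that $k_*=k_0k_1k_2$. Project $T$ to $G_0\times G_1\times G_2$. Let $T'$ be the set of pairs $(x_0,x_1)$ with more than $k_2$ extensions in this projection. Let $T''$ be the set of $x_0$ with more than $k_1$ extensions in $T'$. Then $|T'|\le k_0k_1$ and $|T''|\le k_0$. So $T$ is covered by three sets of the form
$$\{x_0\in T''\},\qquad\{x_1\in A_{x_0}\},\qquad\{x_2\in A_{x_0,x_1}\},$$
with $|A_{x_0}|\le k_1$ and $|A_{x_0,x_1}|\le k_2$.

Consider the set whose condition restricts $x_i$. Unitaries on the factors after $G_i$ do not change the squared norm on this set. Fix $j_0,\dots,j_{i-1}$. This fixes the unitaries on the earlier factors and the offset on $G_i$. Apply (5) in the coordinate $x_i$, for each value of the other coordinates. The average squared norm is at most $\sigma\|z\|^2/3$. Adding the three bounds proves (a).

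(b) Give the offsets $O_j$ on $G_3$ distinct values of $\lambda$, so that their differences are nondegenerate.

For a fixed form $Q'$ on $\mathbb F_h$, each $\xi\ne0$ lies in the radical of $Q'+\operatorname{Tr}(\lambda\xi^2)$ for exactly one $\lambda$. So this radical has average size less than 2 as $\lambda$ varies. Choose the offsets on $G_1$ and $G_2$ one at a time, trying all $\lambda$. Each choice must handle at most $J^2$ forms $Q'$. We can therefore ensure that the difference of the forms of $j$ and $j'$ has a radical of size at most $2J^2$:

- on $G_1$, whenever $j_0\ne j'_0$;
- on $G_2$, whenever $(j_0,j_1)\ne(j'_0,j'_1)$.

A form with a radical of size at most $2J^2$ becomes nondegenerate after adding a form $Q''$ with $|H(Q'')|\le2J^2$. By (1), $W_{-Q''}$ is a combination of $O(1)$ translations with coefficients of modulus at most 1. Absorb these corrections into $X$.

If $j_0\ne j_0'$, the result is long. If $j_0=j_0'$ and $j_1\ne j_1'$, it is short with $H_2=G_2$. Otherwise it is short with $H_1=0$. ∎

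## 5. Quadratic shears

Let $q=3^t$ with $t\mid n$, so that $\mathbb F_q\subseteq\mathbb F_h$. For $\lambda,a\in\mathbb F_q$, the **shear** $\tau_{\lambda,a}$ acts on $G_1\times G_2$ by
$$(x_1,x_2)\longmapsto(x_1,\ x_2+\lambda x_1^2+ax_1),$$
and fixes all other coordinates. It preserves $G_2$-loads and $(G_2\times G_3)$-loads. Shears compose by adding their parameters.

Let $\Gamma=U\times G_1\times G_2$, where $U$ is an $\mathbb F$-vector space of size $\rho h$ with $\rho\le1$. Fix $L\ge1$. Let $\widehat G_1\subseteq\widehat\Gamma$ be the group of characters that depend only on $x_1$. Call $w\in\mathbb C^\Gamma$ **thin** if its Fourier support has $\widehat G_1$-load at most $L$. For $f\ge0$ on $\Gamma$, put
$$\|f\|_*=\sup\Big\{\sum_xf(x)|w(x)|:\ w\text{ thin},\ \|w\|=1\Big\}.$$
This quantity is monotone and subadditive in $f$.

**Lemma 9 (dichotomy).** Let $f\ge0$ be supported on a set of $G_2$-load at most $L$. There are sets $E_{\lambda,a}\subseteq\Gamma$ such that each point belongs to $E_{\lambda,a}$ for at most one value of $\lambda$, and
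$$\big\|(f1_{\Gamma\setminus E_{\lambda,a}})\circ\tau_{\lambda,a}^{-1}\big\|_*\le13q^2nL\rho^{1/8}\,\|f\|\qquad\text{for all }\lambda,a.$$

*Proof.* Assume $\|f\|=1$. Throughout, $g\ge0$ has $\|g\|\le1$ and a support of $G_2$-load at most $L$. This support has at most $L\rho h^2$ points, so
$$\|g\|_1^2\le L\rho h^2.\tag{6}$$
Write $\mathcal E(g)=\|g*g\|^2$ for the additive energy of $g$.

*Step 1: low energy.* Suppose $\mathcal E(g)\le h\sqrt\rho$. Let $\mathcal F$ be the unitary Fourier transform. The Fourier support $T$ of a thin vector has size at most $L|\Gamma|/h$. For every $z$ with $|z|=g$,
$$\|P_T\mathcal Fz\|^4\le|T|\,\|\mathcal Fz\|_4^4=\frac{|T|}{|\Gamma|}\|z*z\|^2\le L\sqrt\rho.$$
Choosing the phases of $z$ to match those of $w$ gives
$$\|g\|_*\le L\rho^{1/8}.\tag{7}$$

*Step 2: a character sum.* Let $\tau=\tau_{\lambda,a}$ with $\lambda\ne0$. Let $\chi$ be a character that is nontrivial on $G_2$, and let $w$ be a thin unit vector. We claim that
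$$\Big|\sum_x\chi(\tau^{-1}x)|w(x)|^2\Big|\le L/\sqrt h.\tag{8}$$
The function $\chi\circ\tau^{-1}$ is $\chi$ times a nondegenerate quadratic phase in $x_1$. By the Gauss sum formula, it equals $\sum_{\zeta\in\widehat G_1}c_\zeta\,\chi\zeta$ with $|c_\zeta|=h^{-1/2}$. Put $y=\mathcal Fw$, and let $C$ range over the cosets of $\widehat G_1$. The left side of (8) is at most
$$h^{-1/2}\sum_{\zeta\in\widehat G_1}\sum_{v\in\widehat\Gamma}|y(v)||y(v\chi\zeta)|=h^{-1/2}\sum_C\|P_Cy\|_1\|P_{C\chi}y\|_1.$$
Thinness gives $\|P_Cy\|_1\le\sqrt L\,\|P_Cy\|$. Now Cauchy–Schwarz proves (8).

*Step 3: high energy.* Suppose $\mathcal E=\mathcal E(g)>h\sqrt\rho$. Put $\tilde g(x)=g(-x)$ and
$$\psi=g*g*\tilde g,\qquad A=\{x\in\operatorname{supp}g:\ \psi(x)>\mathcal E g(x)/2\}.$$
Removing $A$ halves the energy:
$$\mathcal E(g1_{A^c})\le\langle g1_{A^c},\psi\rangle\le\mathcal E/2.\tag{9}$$
We claim that for every shear $\tau$ with nonzero quadratic coefficient,
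$$\|(g1_A)\circ\tau^{-1}\|_*\le2L\rho^{1/8}.\tag{10}$$

Write $\psi=\psi_0+\psi_1$, where $\psi_0$ is the average of $\psi$ over cosets of $G_2$. Let $\bar g$ be the function on $U\times G_1$ obtained by summing $g$ over $G_2$. The load condition gives $\|\bar g\|^2\le L$. Hence
$$\|\psi_0\|_\infty\le h^{-1}\|\bar g\|^2\|\bar g\|_1\le L\|g\|_1/h.$$

The function $\psi_1$ is a combination of characters that are nontrivial on $G_2$. With $\hat g(\chi)=\sum_xg(x)\bar\chi(x)$, the absolute values of its coefficients sum to at most
$$\frac1{|\Gamma|}\sum_\chi|\hat g(\chi)|^3\le\|g\|\sqrt{\mathcal E}\le\sqrt{\mathcal E},$$
by Cauchy–Schwarz and Parseval. So (8) gives, for every thin unit vector $w$,
$$\sum_x\psi(x)|w(\tau x)|^2\le L\|g\|_1/h+L\sqrt{\mathcal E/h}.$$

Now use $g1_A\le2\psi/\mathcal E$ and Cauchy–Schwarz:
$$\Big(\sum_{x\in A}g(x)|w(\tau x)|\Big)^2\le\|g\|_1\cdot\frac2{\mathcal E}\sum_x\psi(x)|w(\tau x)|^2\le2L(u+\sqrt u),\qquad u=\frac{\|g\|_1^2}{h\mathcal E}.$$
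By (6), $u\le L\sqrt\rho$. So the right side is at most $4L^2\rho^{1/4}$, which proves (10).

*Step 4: conclusion.* For each $s=(\lambda,a)$, start with $g=f\circ\tau_s^{-1}$. Repeatedly remove the set $A$ of Step 3, until the energy is at most $h\sqrt\rho$. The initial energy is at most $|\Gamma|\le h^3$, and $h\sqrt\rho\ge1$. So (9) allows at most $6n$ rounds.

Let $A_s$ be the preimage under $\tau_s$ of everything removed. By (7) and (10),
$$\|(f1_{A_s^c})\circ\tau_s^{-1}\|_*\le L\rho^{1/8},\qquad\|(f1_{A_s})\circ\tau_{s'}^{-1}\|_*\le12nL\rho^{1/8},$$
where the second bound holds for every $s'=(\lambda',a')$ with $\lambda'\ne\lambda$. Define
$$E_s=A_s\setminus\bigcup_{s':\,\lambda'\ne\lambda}A_{s'}.$$
No point belongs to two such sets with different $\lambda$. Moreover,
$$f1_{E_s^c}\le f1_{A_s^c}+\sum_{s':\,\lambda'\ne\lambda}f1_{A_{s'}}.$$
Compose with $\tau_s^{-1}$ and use subadditivity. ∎

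The linear term of the shear supplies the thinness that Lemma 9 needs.

**Lemma 10.** Suppose $\beta q\ge2$, and let $S\subseteq G$ have $G_2$-load at most $L_1$. For each $\lambda$, the set $S$ has a $\beta$-cover $(S_a)_{a\in\mathbb F_q}$ such that $\tau_{\lambda,a}(S_a)$ has $G_1$-load at most
$$(1+4n)L_2,\qquad\text{where }L_2=2q^2\,2^{(2/\beta+1)n/t}L_1.$$

*Proof.* We may treat each coset of $G_1\times G_2$ separately. After applying $\tau_{\lambda,0}$, we may also assume $\lambda=0$. We apply Lemma 3 to the partitions by the value of $x_2+ax_1$.

Given $Z\subseteq S$, let $Y$ be the set of values that, for some $a$, have more than $L_2$ preimages in $Z$. Then $|Y|\le q|Z|/L_2$.

Suppose $x_2+ax_1\in Y$ for more than $\beta q$ values of $a$. Taking $b=a^{-1}$, the line $b\mapsto x_1+bx_2$ lies in $\mathbb F_q\cdot Y$ for at least $\beta q/2$ values of $b$. The line passes through $x_1$. By Lemma 4, there are at most $2^{(2/\beta+1)n/t}q|Y|$ possible values of $x_1$. Each accounts for at most $L_1$ points of $Z$, so there are at most $|Z|/2$ such points. Lemma 3 now gives the result. ∎

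## 6. The construction

Fix the unitaries $W_1,\dots,W_J$ of Proposition 8.

**Proposition 11.** There are constants $M$ and $t$ such that, for large $n$ divisible by $t$, one can construct bijections $\pi_1,\dots,\pi_M$ of $G$ with the following property. Let $f\ge0$ have support $S$, with $|S|\le k_*$. Then $S$ has a $(1/J)$-cover $(S_s)$ such that
$$|\langle y,W_{j'}W_j^*z\rangle|\le o(1)\,\|f\|^2\tag{11}$$
for all $s$, all $j\ne j'$, and all $y,z$ with $|y|,|z|\le(f1_{S_s})\circ\pi_s^{-1}$. The $o(1)$ term is uniform in all these choices, including $f$.

*Proof.* Put $\beta=1/(3J)$ and $L=3^{e/10}$. Apply Proposition 6 to $G$ with parameters $\eta/100$ and $\beta$, and with $d=n+e$. This gives subspaces $K_1,\dots,K_D$. Let $\Lambda_r$ be a linear automorphism of $G$ that takes $K_r$ to $G_2\times G_3$.

Choose $q=3^t\ge J^2/\beta$ so large that $2^{(2/\beta+1)/t}\le3^{\eta/25}$. For $s=(r,\lambda,a)$, define
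$$\pi_s=\tau_{\lambda,a}\circ\Lambda_r.$$
Thus $M=Dq^2$. We obtain $S_s$ from $S$ by three rounds of deletion.

1. Since $k_*\le3^{3n-2e}=|G|/3^d$, Proposition 6 gives a $\beta$-cover $(S^r)$ of $S$. The set $\Lambda_r(S^r)$ has $(G_2\times G_3)$-load at most $3^{\eta n/25}\le L$. Delete the points outside $S^r$.

2. Apply Lemma 10 to $\Lambda_r(S^r)$, and delete the points outside the resulting set. After the shear, the $G_1$-load is at most $3^{2\eta n/25+o(n)}\le L$.

3. For each long pair $(j,j')$, write its subspace as $H=U\times G_1\times G_2$, with $U=H_0\times G_3$. Here $\rho=|U|/h\le3^{-e}$. Identify each coset of $H$ with $H$, using a base point in $B\times G_0$. This identification commutes with the shears. On each coset, apply Lemma 9 to $(f1_{S^r})\circ\Lambda_r^{-1}$, and delete the points corresponding to $E_{\lambda,a}$.

A given point is deleted in each of the first two rounds for at most a $\beta$ fraction of $s$. In the third round the fraction is at most $J^2/q\le\beta$. So $(S_s)$ is a $(1/J)$-cover.

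To prove (11), write $W_{j'}W_j^*=XW_Q$ as in Proposition 8(b). Translating $y$ preserves its norm and the loads of its support, and these are the only properties of $y$ that we use. So, at the cost of a constant factor, it suffices to bound $\langle y,W_Qz\rangle$. The operator $W_Q$ acts separately on the cosets of $H=H(Q)$.

*Short pairs.* Each coset contains at most $L|H_1|$ points of each of the two supports. By (1), the corresponding submatrix has norm at most
$$\frac{L|H_1|}{\sqrt{|H_1||H_2||G_3|}}\le L\,3^{-e/2}=o(1).$$

*Long pairs.* On a coset, write $Q^*(v-x)=Q^*(v)+Q^*(x)+b(v,x)$. The bilinear form $b$ is nondegenerate and is a direct sum over $U$, $G_1$ and $G_2$. So the map $v\mapsto\omega^{-b(v,\cdot)}$ is an isomorphism from $H$ to $\widehat H$ that takes $G_1$ to $\widehat G_1$.

The support of $y$ has $G_1$-load at most $L$. By (1), on each coset $C$ the function $W_Q^*y$ therefore has the same absolute value as a thin vector of norm $\|P_Cy\|$. Let $f_C$ be the restriction of $f\circ\Lambda_r^{-1}$ to $C$. Lemma 9 bounds the contribution of $C$ by
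$$13q^2nL\,3^{-e/8}\,\|f_C\|\,\|P_Cy\|.$$
Sum over $C$ by Cauchy–Schwarz. The total is at most $13q^2n\,3^{-e/40}\|f\|^2=o(1)\|f\|^2$. ∎

The last ingredient has constant size.

**Lemma 12.** If $J\ge36R$, there is a rational $JM\times RM$ matrix $V$ with orthonormal columns and the following property. Split $V$ into $M$ blocks $V_s$ of $J$ rows each. For every $I\subseteq[M]$ with $|I|\le M/J$, the submatrix $V_I$ formed by the blocks in $I$ satisfies $\|V_I\|^2<81R/J$.

*Proof.* Let $Z$ be a standard Gaussian matrix of this size. Each $Z_I$ has at most $M$ rows. Apply Fact B with deviation $2\sqrt M$. With probability at least $1-(2^M+1)e^{-2M}>0$, every $Z_I$ has norm at most $4\sqrt{RM}$, and
$$s_{\min}(Z)\ge\sqrt{JM}-3\sqrt{RM}\ge\sqrt{JM}/2.$$
Then $Z(Z^{\mathsf T}Z)^{-1/2}$ has the required property with 64 in place of 81. By the Cayley transform, rational matrices are dense among matrices with orthonormal columns. So a rational example exists, and enumeration finds one. ∎

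### Proof of Theorem 1

Put $\eta=\varepsilon/2$ and $\sigma=\delta^2/(10^4R)$. Take $W_1,\dots,W_J$ from Proposition 8. Applying part (a) to $z=W_1^*1_{\{0\}}$ shows that $\sigma J\ge1$, so $J\ge36R$. Take $\pi_1,\dots,\pi_M$ from Proposition 11 and $V$ from Lemma 12.

Regard an input as a function $x:G\to\mathbb C^{RM}$. Define $x_{s,j}\in\mathbb C^G$ by
$$x_{s,j}(\pi_s(i))=(V_s\,x(i))_j ,$$
and set
$$\boxed{\ \Phi x=\Big(\sum_{j=1}^JW_j^*\,x_{s,j}\Big)_{s\in[M]}\ }$$
This matrix has $M|G|$ rows and $RM|G|$ columns.

**Restricted isometry.** Let $x$ be a unit vector with at most $k_*$ nonzero entries. Put $f(i)=\|x(i)\|$, and let $S$ be the support of $f$. Then
$$\|f\|=1,\qquad|S|\le k_*,\qquad|x_{s,j}|\le f\circ\pi_s^{-1},\qquad\sum_{s,j}\|x_{s,j}\|^2=1.$$

Take the cover $(S_s)$ from Proposition 11. Write $x_{s,j}=g_{s,j}+b_{s,j}$, where $g_{s,j}$ is the restriction of $x_{s,j}$ to $\pi_s(S_s)$. For $i\in S$, the set $I(i)=\{s:i\notin S_s\}$ has size at most $M/J$. So Lemma 12 gives
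$$\sum_{s,j}\|b_{s,j}\|^2=\sum_{i\in S}\|V_{I(i)}x(i)\|^2\le81R/J.$$

For fixed $s$, all the $b_{s,j}$ are supported on $\pi_s(S)$. The adjoint form of Proposition 8(a) therefore gives
$$\sum_s\Big\|\sum_jW_j^*b_{s,j}\Big\|^2\le\sigma J\cdot\frac{81R}J=(0.09\,\delta)^2.$$

For the other part, expand the square. There are at most $MJ^2$ cross terms, and each is $o(1)$ by (11). Hence
$$\sum_s\Big\|\sum_jW_j^*g_{s,j}\Big\|^2=\sum_{s,j}\|g_{s,j}\|^2+o(1).$$
The sum on the right lies between $1-81R/J\ge1-0.0081\,\delta^2$ and $1$. By the triangle inequality, $\big|\|\Phi x\|-1\big|\le0.1\,\delta$ for large $n$. Thus $\delta_k(\Phi)\le\delta/4$ for every $k\le k_*$.

**Real entries and arbitrary $m$.** Run the construction with $4R$ in place of $R$, and stack the real and imaginary parts. This preserves $\|\Phi x\|$ for real $x$. The result is a real $m'\times2Rm'$ matrix, with $m'=2M\,3^{4n-e}$. Normalizing its columns leaves the restricted isometry constant at most $(\delta/2)/(1-\delta/4)\le\delta$.

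Given $m$, choose the largest multiple $n$ of $t$ for which $m'\le m$. Then $m=O(m')$. Take the direct sum of $\lfloor m/m'\rfloor$ copies of the matrix, which has at least $Rm$ columns. Add zero rows and delete surplus columns to obtain an $m\times Rm$ matrix. None of these operations increases $\delta_k$. Finally, $m=O(3^{4n})$, so for large $m$,
$$k_*=\Omega\big(3^{(3-5\eta)n}\big)=\Omega\big(m^{3/4-5\eta/4}\big)\ge m^{3/4-\varepsilon}.$$

**Running time.** The algorithm finds the maps of Fact A, does linear algebra over finite fields, chooses the offsets by trying all $\lambda\in\mathbb F_h$, and finds the constant-size matrix $V$. It then writes down $\Phi$, whose entries lie in $\mathbb Q(\omega)$. The covers and deletions occur only in the analysis. The total time is $C(\varepsilon,\delta,R)\,m^{C_1}$, with $C_1$ absolute. ∎

### Proof of Corollary 2

Given the absolute constants of Fact A, all constants and thresholds above are computable from $\varepsilon,\delta,R$. In particular, the compactness arguments in Lemma 5 concern explicit continuous functions on fixed simplices, so a grid search makes them effective.

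For $i\ge3$, take $\varepsilon=\delta=1/i$ and $R=i$. There is a computable threshold $m_i$ beyond which the algorithm is correct and runs in time $m^{C_1+1}$. Given $m$, spend $m$ steps computing $m_3,m_4,\dots$, and use the largest $i$ found with $m_i\le m$. This $i$ tends to infinity with $m$. ∎

**Remark.** The exponent $3/4$ is set by Step 1 of Lemma 9. A character restricted to a set of density $1/h$ has a $1/h$ fraction of its squared norm at a single frequency. So the fourth-moment bound is trivial for frequency sets of size $h^2$, which have density $1/h$ in a group of size $h^3$. A larger exponent by this route would need a replacement for that bound.
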